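\documentclass[a4paper,11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{assumption}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbf E}
\newcommand{\lL}{\mathcal L}
\newcommand{\eE}{\mathcal E}
\newcommand{\eps}{\varepsilon}
\renewcommand{\d}{\partial}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\supp}{supp}

\title{Hairer--Quastel growth models at fixed asymmetry --\\ KPZ exponents for non-convex nonlinearities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
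We study the continuous growth models of Hairer and Quastel on the line, with the asymmetry small but fixed and time going to infinity. The nonlinearity need not be convex. We ask instead that the coupling constant from the weak universality theorem be positive at every tilt. We prove that at almost every slope the height variance is $t^{2/3}$, up to a logarithmic factor in the lower bound. At every slope, including slope zero, its exponent is within $\kappa$ of $2/3$, where $\kappa$ tends to zero with the asymmetry. These models have no known invariant measure, no Galilean symmetry, and no representation as an extremum over paths.

The proof combines an integration by parts along spatial translations, following Gu and Quastel, with a new observation: a local change in the noise hardly affects the weight that $F''$ carries in the second variation of the height. Averaging over the noise therefore restores convexity, uniformly in time.
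\end{abstract}

\tableofcontents

\section{Introduction}

This article concerns the long-time fluctuations of the growth model
\begin{equation}\label{e:model}
\d_t h=\d_x^2h+\sqrt\eps\,F(\d_xh)+\xi,\qquad (t,x)\in\RR^+\times\RR,
\end{equation}
where $F$ is a general growth mechanism and $\xi$ is a Gaussian field that is smooth in both space and time. The asymmetry $\eps$ is small, but we do not send it to zero. We show that \eqref{e:model} has the scaling exponents of the KPZ class for a large family of non-convex $F$.

\subsection{Motivation}

Hairer and Quastel \cite{HQ} proved that, for an even polynomial $F$, the model \eqref{e:model} on a circle of length $\eps^{-1}$ rescales to the KPZ equation as $\eps\to0$. The limiting coupling constant is $\frac12\EE F''(\Psi)$, where $\Psi$ is the stationary slope of the linear equation. It can have the opposite sign to $F''(0)$. Their theorem was extended to non-Gaussian noise in \cite{HS} and to non-polynomial $F$ in \cite{GP,HX}. Kong, Wang and Xu \cite{KWX} then treated a non-polynomial $F$, a Poisson noise and a higher order smoothing together.

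These results describe times of order $\eps^{-2}$. The prediction that motivates them \cite{KPZ} is about one fixed model at arbitrarily large times: the height should fluctuate on the scale $t^{1/3}$, and disturbances should spread on the scale $t^{2/3}$. Convergence to the KPZ equation does not imply this for any single value of $\eps$.

The main route to these exponents without exact formulae is the coupling method \cite{CG,BS,BQS,BKS,LNS,GK}. A recent general version is due to Ko\l odziejek, Sorensen and Zeng \cite{KSZ}. The method needs an explicit family of invariant measures, together with a convexity property of the microscopic rule. Convergence to the directed landscape has recently been reported for planar first- and last-passage percolation, under model-specific assumptions, in preliminary preprints of Armstrong and of Bou-Rabee, Yang and Zhang; see the account in \cite[Section~1.1]{KSZ}. Those conclusions are finer than exponents. They concern heights that are extrema over paths, and hence convex or concave functions of the data. We do not use them.

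For \eqref{e:model} no invariant measure is known. If $F''$ changes sign, the height is the value of a two-player game, and the equation gives no convexity in the data. This is also the case in which the formula of Hairer and Quastel says the most, since the sign of the nonlinearity is then decided by the noise. We show that this averaging governs the model at all times.

\subsection{Main result}

Let $W$ be a space-time white noise on $\RR^2$. Let $\theta\in C_c^\infty(\RR^2)$ have integral one, and put $\xi=\theta*W$. Let $P$ be the heat kernel, let $\Psi=\d_xP*\xi$ be the free field, and write $\varsigma^2=\EE\Psi^2$. The coupling constant of an interface with tilt $p$ is
\[
a(p)=\tfrac12\,\EE F''(p+\Psi).
\]

\begin{assumption}\label{as:F}
We have $F\in C^2(\RR)$, and there are $M>1$ and $c,C>0$ such that, with $\varpi(p)=(1+|p|)^{-M}$,
\[
|F''(p)|\le C\varpi(p),\qquad a(p)\ge c\,\varpi(p)\qquad\text{for all }p\in\RR .
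\]
\end{assumption}

In particular $F$ is Lipschitz. No symmetry of $F$ or $\theta$ is needed. A negative coupling constant is covered by replacing $h$ with $-h$.

\begin{rmk}
Take $F(u)=\sqrt{1+u^2}+F_1(u)$ with $F_1\in C_c^2(\RR)$, and $M=3$. In the contribution of $F_1$ to $a(p)$, both derivatives can be moved to the Gaussian density. For given $\theta$ and $\supp F_1$, the assumption therefore holds when $\|F_1\|_{L^1}$ is small, however negative $F_1''$ may be.

It also holds for an \emph{arbitrary} $F_1$ once $\varsigma$ is large. Indeed, with $z=p/\varsigma$, the contribution of $F_1$ is $O(\varsigma^{-3}e^{-z^2/4})$. That of $\sqrt{1+u^2}$ is at least $c\varsigma^{-3}(1+|z|)^{-3}$, and is of order $\varsigma^{-1}$ for bounded $z$. So $F$ can have any prescribed shape on a bounded interval.
\end{rmk}

Let $\psi$ solve $\d_t\psi=\d_x^2\psi+\xi$ on $\RR^2$, with $\d_x\psi=\Psi$ and $\psi(0,0)=0$. Let $h^p$ solve \eqref{e:model} with
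\[
h^p(0,x)=px+\psi(0,x).
\]
Thus the asymmetry is switched on at time zero, in the equilibrium of the symmetric model.

\begin{thm}\label{thm:main}
Let Assumption~\ref{as:F} hold and let $\kappa\in(0,1)$. There is $\eps_0>0$ such that the following is true for every fixed $\eps\in(0,\eps_0]$.
\begin{enumerate}
\item[(i)] The velocity $v(p)=\lim_{t\to\infty}\EE h^p(t,0)/t$ exists. It is $C^1$ and strictly convex.
\item[(ii)] For almost every $p$, and in fact wherever $v$ is twice differentiable, there is $C<\infty$ such that for all large $t$,
\[
t^{2/3}(\log t)^{-5M}\le\inf_x\Var h^p(t,x)\le\Var h^p\big(t,-v'(p)t\big)\le C\,t^{2/3}.
\]
\item[(iii)] For every $p$ and all large $t$,
\[
t^{2/3-\kappa}\le\inf_x\Var h^p(t,x)\le\Var h^p\big(t,-v'(p)t\big)\le t^{2/3+\kappa}.
\]
\item[(iv)] Uniformly in $p$, $t$ and $x$, we have
$\Var\big(h^p(t,x)-h^p(t,0)\big)=\big(\tfrac12+O(\sqrt\eps)\big)|x|+O(1)$.
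\end{enumerate}
The bounds in (ii) and (iii) also hold for $\EE|X-v'(p)t|$, where $X$ is the foot of the backward characteristic from $(t,0)$, defined in Section~\ref{s:char}.
\end{thm}

\begin{proof}
Part (iv) is contained in Proposition~\ref{p:profile}. The other statements are deduced in Section~\ref{s:end} from Propositions~\ref{p:every} and~\ref{p:ae}.
\end{proof}

There are three difficulties. The first is the lack of convexity. The second derivative of the height with respect to the initial data is a space-time integral of $F''(\d_xh)$ against a positive weight. This weight depends on the whole past and future, and may be carried by very rare configurations. So one cannot simply replace $F''$ by its mean. The key observation is Lemma~\ref{l:response}. A unit shift of the noise near a point moves the slope there by about $\varsigma$, but changes the weight only by a factor $1+O(\sqrt\eps)$. This holds for every realisation and every time horizon. Integrating over that one Gaussian coordinate turns $F''$ into $2a$.

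The second is that, without an invariant measure, the usual identity between the variance and $\EE|X|$ is unavailable. We recover it up to a relative error $O(\sqrt\eps)$. For this we adapt the integration by parts of Gu and Quastel \cite{GQ}, together with their use of the exchangeability of two paths after they meet. They introduced both to prove the invariance of white noise for the KPZ equation.

The third is the curvature of $v$. We bound it from below by shearing the noise, a device used by Bakhtin and Dow \cite{BD} for convex models. For the upper bound, convexity only gives almost every slope. To reach every slope, we show that the curvature of $\EE h^p(t,0)/t$ grows by at most a fixed factor when $t$ is multiplied by a large number. This iteration is in the spirit of large-scale regularity in homogenisation \cite{AL}.

\begin{rmk}
We obtain exponents, not the limiting law. We do not treat the Poisson noise or the higher order smoothing of \cite{KWX}. We also need $a(p)>0$ at all tilts, although $a(0)\neq0$ should suffice near slope zero.
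\end{rmk}

\subsection*{Notations}

We write $\beta=\sqrt\eps$ and $u=\d_xh$. After a translation and a parabolic rescaling, which preserve Assumption~\ref{as:F}, we may assume that $\supp\theta\subset[0,1]\times[-1,1]$. We always take $\beta$ small in terms of $F$ and $\theta$, and in particular $\beta\|F'\|_\infty\le\frac12$.

Unless stated otherwise, $c$, $C$ and $O(\cdot)$ depend only on $F$ and $\theta$, and \emph{not on $\beta$, $p$ or $t$}. The threshold in ``large $t$'' may depend on $\beta$. Space-time points are written $z=(s,y)$ and $z'=(s',y')$. The symbol $\iint$ without a domain means integration over $[0,t]\times\RR$.

\subsection*{Structure of the article}

Section~\ref{s:lin} collects deterministic facts on the linearised equation. Section~\ref{s:conv} proves convexity after averaging, and Section~\ref{s:ibp} carries out the integration by parts. Section~\ref{s:curv} compares the curvature of the mean height with the spread of the characteristic. Section~\ref{s:large} passes to large times.

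\section{The linearised equation}\label{s:lin}

\subsection{Characteristics}\label{s:char}

For a deterministic Lipschitz function $f$, let $h=h^f$ solve \eqref{e:model} with $h(0,\cdot)=\psi(0,\cdot)+f$. Since $F$ is Lipschitz, Picard iteration for $\d_x(h-\psi)$ in a weighted supremum norm gives a unique solution of polynomial growth, with all moments finite. The difference of two solutions solves a linear equation with drift bounded by $\frac12$, which gives the comparison principle. As $F''$ is bounded and continuous, we may differentiate twice with respect to the data. Put
\[
b=\beta F'(u)\mathbf 1_{t>0},\qquad \lL=\d_t-\d_x^2-b\,\d_x ,
\]
and let $\Gamma(z;z')$, for $s'<s$, be the fundamental solution of $\lL$.

The \emph{backward characteristic} from $(t,x)$ is the diffusion
\[
X_s=x+\int_s^tb(r,X_r)\,dr+\sqrt2\,B_{t-s},\qquad s\le t,
\]
where $B$ is an independent Brownian motion. Given the noise, $X_s$ has density $\Gamma((t,x);(s,\cdot))$. We write $\E$ for the average over $B$ alone, and $\EE$ for the average over everything. By default the path starts at $(t,0)$, and then $X=X_0$ and $G=\Gamma((t,0);\cdot)$.

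Let $r=s-s'\le\tau$, $x=y-y'$ and $j\in\{0,1\}$. We have the standard bounds
\begin{equation}\label{e:gauss}
\begin{gathered}
\Gamma\ge c_\tau r^{-1/2}e^{-x^2/(3r)},\qquad |\d_y^j\Gamma|\le C_\tau r^{-(1+j)/2}e^{-x^2/(5r)},\\
|\d_y^j(\Gamma-P)|\le C_\tau\beta\, r^{-j/2}e^{-x^2/(5r)} .
\end{gathered}
\end{equation}
The first follows from Girsanov's formula for the Brownian bridge and Jensen's inequality. The others follow by summing the Duhamel series.

Write $\langle G,g\rangle_s=\int G(s,y)g(s,y)\,dy$. Green's formula reads
\begin{equation}\label{e:green}
\int_{s_0}^{s_1}\!\!\int G\,\lL g=\langle G,g\rangle_{s_1}-\langle G,g\rangle_{s_0}.
\end{equation}
If $\lL g=0$ on $[s_0,t]$, then $\lL(g^2)=-2(\d_xg)^2$, and so
\begin{equation}\label{e:energy}
2\int_{s_0}^t\!\int G\,(\d_xg)^2=\langle G,g^2\rangle_{s_0}-g(t,0)^2 .
\end{equation}

Let $\nabla$ denote differentiation of $h^f(t,0)$ with respect to $f$. For Lipschitz $f_1$ and $f_2$,
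\begin{equation}\label{e:variation}
\nabla h[f_1]=\E f_1(X),\qquad \nabla^2h[f_1,f_2]=\beta\iint G\,F''(u)\,w_1w_2 .
\end{equation}
Here $w_i=\d_xg_i$, where $\lL g_i=0$ and $g_i(0,\cdot)=f_i$. These gradients solve
\begin{equation}\label{e:w}
\d_tw=\d_x(\d_xw+bw),
\end{equation}
so $w_i\ge0$ if $f_i$ is non-decreasing. Finally, set $m_t(p)=\EE h^p(t,0)$. Then $m_t'(p)=\EE X^p$, and for $t\ge1$,
\begin{equation}\label{e:trivial}
|m_t'|\le t,\qquad |m_t''|\le Ct^2 .
\end{equation}

\subsection{A weighted gradient bound}

Let $\hat\Gamma$ be the fundamental solution of \eqref{e:w}. It is the transition density of the forward diffusion with drift $-b$. The next lemma gives relative bounds, which remain useful where $G$ or $w$ is very small.

\begin{lem}\label{l:near}
Let $0<s<t$ and $\tau>0$. Let $w\ge0$ solve \eqref{e:w} with bounded initial data. Then
\begin{align*}
\int_s^{(s+\tau)\wedge t}\!\!\int e^{-|y'-y|}\,G(z')\,|\d_{y'}\Gamma(z';z)|\,dz'&\le C_\tau G(z),\\
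\int_{(s-\tau)_+}^{s}\int e^{-|y'-y|}\,|\d_{y'}\hat\Gamma(z;z')|\,w(z')\,dz'&\le C_\tau w(z).
\end{align*}
\end{lem}

\begin{proof}
Put $g(r,x)=\Gamma(z+(r,x);z)$ for $0<r\le\tau$. The kernel $\hat\Gamma$ is totally positive by the Karlin--McGregor theorem \cite{KM}, so \eqref{e:w} preserves the sign pattern $(+,-)$. Approximating the Dirac mass by unimodal bumps, we see that $g(r,\cdot)$ is unimodal.

By \eqref{e:gauss}, there is $K\ge1$ such that its maximum lies in $\{|x|\le K\sqrt r\}$. On that set $|\d_xg|\le Cr^{-1/2}g$, and outside it $x\,\d_xg\le0$.

Let $\varphi(r,x)=-\exp(-\sqrt{r+x^2})$. Then $|\varphi|\le1$, $|\d_x\varphi|\le1$ and $|\lL\varphi|\le Cr^{-1/2}$. Moreover $\sgn(x)\,\d_x\varphi\ge ce^{-|x|}$ for $|x|\ge\sqrt r$. Since $\lL(\varphi g)=g\lL\varphi-2\d_x\varphi\,\d_xg$, we obtain
\[
e^{-|x|}|\d_xg|\le C_1\lL(\varphi g)+C_2r^{-1/2}g ,
\]
with constants depending on $\tau$. Integrate this against $G$. By \eqref{e:green} and the Chapman--Kolmogorov identity $\langle G,g\rangle=G(z)$, the first bound follows.

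Reversing time turns $\hat\Gamma$ into a kernel of the same type as $\Gamma$. The first bound then gives the second for $w=\hat\Gamma(\cdot\,;(0,y_0))$, and we integrate over $y_0$.
\end{proof}

\section{Convexity after averaging}\label{s:conv}

\subsection{A one-dimensional Gaussian integral}

Let $\gamma$ be the standard Gaussian measure on $\RR$.

\begin{lem}\label{l:1d}
There is $\varrho\in(0,\varsigma/2)$ with the following property. Let $U\in C^1(\RR)$ and let $N>0$ be locally Lipschitz, with $|U'-\varsigma|\le\varrho$ and $|N'|\le\varrho N$. Then every locally Lipschitz $w\in L^2(N\gamma)$ satisfies
\[
\int F''(U)\,w^2N\,d\gamma\ge c\int\varpi(U)\,w^2N\,d\gamma-C\int(w')^2N\,d\gamma .
\]
\end{lem}

\begin{proof}
Normalise $N(0)=1$ and put $q=U(0)$. The image of $N\gamma$ under $U-q$ has a density bounded by $Ce^{-cx^2}$. As $\varrho\to0$, this density converges pointwise to that of $\Psi$, uniformly in $U$ and $N$. Also $|F''(q+x)|\le C\varpi(q+x)\le C\varpi(q)(1+|x|)^M$. By dominated convergence,
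\[
\int F''(U)N\,d\gamma=2a(q)+o(1)\varpi(q),\qquad \int\varpi(U)N\,d\gamma\le C\varpi(q),
\]
uniformly in $q$.

Let $\pi$ be the probability measure proportional to $\varpi(U)N\gamma$, and put $g=F''(U)/\varpi(U)$. For small $\varrho$, we have shown that $\pi(g)\ge c$, while $|g|\le C$. Writing $w=\pi(w)+(w-\pi(w))$ and using Young's inequality gives
\[
\pi(gw^2)\ge\tfrac c2\,\pi(w^2)-C\Var_\pi(w).
\]
The function $\log(d\pi/d\gamma)$ has Lipschitz constant at most $C$. Hence $\Var_\pi(w)\le C\pi((w')^2)$ by Muckenhoupt's criterion \cite{Mu}. It remains to use $\varpi\le1$.
\end{proof}

\subsection{Response to a local shift of the noise}

We have $\varsigma=\|\d_xP*\theta\|_{L^2}$. So we can fix $e\in C_c^\infty(\RR^2)$ with $\|e\|_{L^2}=1$, and a small square around the origin on which
\[
|\d_xP*\theta*e-\varsigma|\le\varrho/2 .
\]
Tile $\RR^2$ by translates $Q$ of this square, and let $e_Q$ be the corresponding translates of $e$. Fix $T\ge1$ such that $\supp\theta+\supp e_Q\subset z+[-T,T]^2$ for all $z\in Q$. None of these choices depends on $\beta$.

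For a given $Q$, a dot denotes the derivative under the shift of $W$ in the direction $e_Q$.

\begin{lem}\label{l:response}
Let $z\in Q$ with $0<s<t$. Let $w\ge0$ solve \eqref{e:w} with bounded deterministic initial data. For every $f$ and every realisation of the noise,
\[
|\dot u(z)-\varsigma|\le\varrho,\qquad |\dot G(z)|\le C\beta\,G(z),\qquad|\dot w(z)|\le C\beta\,w(z).
\]
Moreover $|\dot h|\le C$ everywhere, and $|\dot u(z')|\le Ce^{-|y'-y|}\mathbf 1_{s'\ge s-T}$ for $s'\le s+10T$.
\end{lem}

\begin{proof}
Let $k$ solve $\lL k=\theta*e_Q$ and vanish before time $s-T$. Then $\dot h=k-k(0,0)$ and $\dot u=\d_xk$. The bound on $\dot h$ follows from the maximum principle. The bounds on $\dot u$ follow from \eqref{e:gauss}, as $\beta$ is small. Note that $|\dot b|\le C\beta|\d_xk|$. Duhamel's formula gives
\[
\dot w(z)=-\int_0^s\!\!\int\d_{y'}\hat\Gamma(z;z')\,\dot b(z')w(z')\,dz',\qquad
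\dot G(z)=\int_s^t\!\!\int G(z')\,\dot b(z')\,\d_{y'}\Gamma(z';z)\,dz' .
\]
Put $\tau=10T$. Lemma~\ref{l:near} bounds the first integral, and the part $s'\le s+\tau$ of the second.

It remains to treat $s+\tau\le s'\le t$. There both $k$ and $g=\Gamma(\cdot\,;z)$ solve the homogeneous equation. By Cauchy--Schwarz and \eqref{e:energy}, this part is at most
\[
C\beta\,\langle G,k^2\rangle_{s+\tau}^{1/2}\,\langle G,g^2\rangle_{s+\tau}^{1/2}.
\]
At the point $(s+\tau,y+x)$, the bounds \eqref{e:gauss} give $g^2\le Cg$ and
\[
k^2\le C\exp\Big(-\frac{2(|x|-T)_+^2}{55\,T}\Big)\le C\exp\Big(-\frac{x^2}{30\,T}\Big)\le Cg .
\]
Since $\langle G,g\rangle_{s+\tau}=G(z)$, this part is also at most $C\beta G(z)$.
\end{proof}

\subsection{Positivity of the second variation}

Call a positive random variable $\Phi\in L^2$ \emph{slowly varying} if $|\dot\Phi|\le\varrho\Phi/2$ for every $Q$, in the Lipschitz sense.

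\begin{prop}\label{p:convex}
Let $f_1,f_2$ be Lipschitz and non-decreasing, and let $\Phi$ be slowly varying. Then for every $f$ and every $t>0$,
\[
\EE\Big[\Phi\iint G\,F''(u)\,w_1w_2\Big]\ge c\,\EE\Big[\Phi\iint G\,\varpi(u)\,w_1w_2\Big].
\]
\end{prop}

\begin{proof}
We may assume that neither $f_i$ is constant, so that $w_i>0$. Fix $z\in Q$ and condition on the component of $W$ orthogonal to $e_Q$. Then $U=u(z)$ and $N=\Phi\,G(z)w_1(z)w_2(z)$ are functions of the standard Gaussian $W(e_Q)$. By Lemma~\ref{l:response} they satisfy the hypotheses of Lemma~\ref{l:1d}. Apply that lemma with $w=1$, and integrate over $z$.
\end{proof}

The two quantities that we will compare are
\[
\ell_t(p)=\big(\EE|X^p-m_t'(p)|^2\big)^{1/2},\qquad \Delta_t(p,\delta)=m_t'(p+\delta)-m_t'(p-\delta).
\]

\begin{cor}\label{c:convex}
\emph{(a)} The function $m_t$ is convex. If $w$ solves \eqref{e:w} with $w(0,\cdot)=1$, and $\Phi$ is slowly varying, then
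\[
m_t''(p)\ge c\beta\,\EE\iint G\varpi(u)w^2,\qquad
\EE\big[\Phi\,|\d_p^2h^p(t,0)|\big]\le C\,\EE\big[\Phi\,\d_p^2h^p(t,0)\big].
\]
\emph{(b)} If $\tilde f-f$ is non-decreasing, then under $\EE$ the variable $X^{\tilde f}$ stochastically dominates $X^f$. In particular, if $|f'-p|\le\delta$, then
\begin{equation}\label{e:order}
\EE|X^f-m_t'(p)|\le\ell_t(p)+\Delta_t(p,\delta).
\end{equation}
\end{cor}

\begin{proof}
Part (a) follows from \eqref{e:variation} and $|F''|\le C\varpi$. For (b), let $f_1$ be Lipschitz and non-decreasing. Along the segment from $f$ to $\tilde f$, the derivative of $\EE f_1(X)$ is $\EE\nabla^2h[f_1,\tilde f-f]\ge0$. Consequently, with $x_*=m_t'(p)$,
\[
\EE(X^f-x_*)_+\le\EE(X^{p+\delta}-x_*)_+\le\EE(X^p-x_*)_++m_t'(p+\delta)-m_t'(p).
\]
The negative part is treated in the same way.
\end{proof}

\section{Integration by parts along translations}\label{s:ibp}

In this section $h=h^p$, and only the boundedness of $F'$ is used in the estimates.

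\subsection{The bracket of two heights}

Let $D$ be the Malliavin derivative with respect to $W$. For a random variable $\mathfrak F$, let $\mathfrak F_x$ be its value at the translated noise $W(\cdot,\cdot+x)$. If $D\mathfrak F$, $\d_yD\mathfrak F$ and $D\mathfrak G$ are square integrable, then
\begin{equation}\label{e:ward}
\d_x\,\EE(\mathfrak F_x\mathfrak G)=-\EE\{\mathfrak F_x,\mathfrak G\},\qquad
\{\mathfrak F,\mathfrak G\}:=\langle\d_yD\mathfrak F,D\mathfrak G\rangle_{L^2(\RR^2)} .
\end{equation}
Indeed, if $f_n$ and $g_n$ are the chaos kernels of $\mathfrak F_x$ and $\mathfrak G$, both sides equal $-\sum_nn\,n!\,\langle\d_{y_1}f_n,g_n\rangle$.

Put $\check\theta=\theta(-\,\cdot)$ and $S=-\d_x(\theta*\check\theta)$. The kernel $S$ is odd and is supported in $[-1,1]\times[-2,2]$. We have
\[
D\big(h(z)-h(z')\big)=\check\theta*\big(\Gamma(z;\cdot)-\Gamma(z';\cdot)\big).
\]
The difference of kernels has a deterministic bound in $L^2(\RR^2)$, because at negative times it is the heat flow of a measure with mass zero and bounded first moment. So the bracket of two height differences expands bilinearly in
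\[
A(z,z')=\lim_{n\to\infty}\int_{s_1\vee s_2\ge-n}\Gamma(z;z_1)\,S(z_1-z_2)\,\Gamma(z';z_2)\,dz_1dz_2 .
\]
This quantity is antisymmetric. The next lemma shows that the limit exists and is almost deterministic.

\begin{lem}\label{l:bracket}
There is a smooth odd function $\phi$, with $|\phi(r)-\frac14|+|\phi'(r)|\le Ce^{-r}$ for $r\ge0$, such that the following holds. Let $x>x'$, and let $X,X'$ be characteristics from $(t,x)$ and $(t,x')$ with independent Brownian motions. Then
\begin{equation}\label{e:bracket}
\big|A((t,x),(t,x'))-\phi(x-x')\big|\le C\beta\min\big(x-x',\ \E e^{-(X_0-X_0')_+}\big).
\end{equation}
Moreover, for all $x$ and $y$,
\begin{equation}\label{e:bracket2}
\big|A((t,x),(0,y))-\E\phi(X_0-y)\big|\le C\int_0^{1\wedge t}\E e^{-|X_s-y|}\,ds .
\end{equation}
\end{lem}

\begin{proof}
Define
\[
\Pi_s(y,y')=\int_0^1\!\!\int\Gamma\big((s,y);(s-r,y_1)\big)\,S(-r,y_1-y')\,dy_1dr,
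\]
and $\pi_s(y,y')=\Pi_s(y,y')-\Pi_s(y',y)$. The Markov property at time $s_1\vee s_2$ and the oddness of $S$ give
\[
A((t,x),(t,x'))=\lim_{n\to\infty}\E\int_{-n}^t\pi_s(X_s,X_s')\,ds .
\]
Let $\sigma$ be the first time, going backwards, at which the two paths meet. It is finite, since $b=0$ at negative times. Beyond $\sigma$ the paths are exchangeable, while $\pi_s$ is antisymmetric. So the integral can be restricted to $s>\sigma$.

When $b=0$, we have $\Pi_s(y,y')=\Pi^0(y-y')$ and $\pi_s(y,y')=\pi^0(y-y')$, where $\Pi^0$ and $\pi^0$ have Gaussian decay, and
\[
\int_0^\infty r\,\pi^0(r)\,dr=\int_\RR r\,\Pi^0(r)\,dr=\int_{-1}^0\!\int\theta*\check\theta=\tfrac12 .
\]
In general, \eqref{e:gauss} gives $|\pi_s(y,y')-\pi^0(y-y')|\le C\beta e^{-|y-y'|}\mathbf 1_{s>0}$.

Define $\phi$ by $-2\phi''=\pi^0$ and $\phi(0)=\phi'(\infty)=0$. Then $\phi(\infty)=\frac14$. The gap $R_s=X_s-X_s'$ has quadratic variation $4\,ds$. Its drift is $O(\beta)$, is at most $1$ in absolute value, and vanishes for $s\le0$. It\^o's formula for $\phi(R_s)$ therefore yields
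\[
|A-\phi(x-x')|\le C\beta\,\E\int_{\sigma\vee0}^te^{-R_s}\,ds .
\]
It\^o's formula for $e^{-R_s}$ bounds the last expectation by $\E e^{-R_{\sigma\vee0}}-e^{-(x-x')}$. This is at most $x-x'$. It is also at most $2\E e^{-(R_0)_+}$, because on $\{\sigma>0\}$ the gap $R_0$ is negative with conditional probability $\frac12$. This proves \eqref{e:bracket}, with no error when $t=0$.

For \eqref{e:bracket2}, the region $s_1\le0$ contributes exactly $\E\phi(X_0-y)$. The remaining region has $0<s_1\le1\wedge t$, and gives the error term.
\end{proof}

\subsection{The variance of the height}

\begin{prop}\label{p:var}
For all $t$, $p$ and $x_*$,
\[
\Var h^p(t,-x_*)=\Var\big(h^p(t,0)-h^p(0,x_*)\big)=\big(\tfrac12+O(\beta)\big)\,\EE|X^p-x_*|+O(1).
\]
\end{prop}

\begin{proof}
The first equality holds by translation invariance. Let $J_x=h(t,x)-h(0,x+x_*)$ and $Y=X-x_*$. Translations of white noise are mixing, so \eqref{e:ward} gives $\Var J_0=\int_0^\infty\EE\{J_x,J_0\}\,dx$. We expand the bracket into four terms and apply Lemma~\ref{l:bracket}. By stationarity, the main terms contribute
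\[
\EE\int_0^\infty\big(2\phi(x)-\phi(x+Y)-\phi(x-Y)\big)\,dx=2\,\EE\int_0^{|Y|}\phi=\tfrac12\EE|Y|+O(1).
\]
The errors from \eqref{e:bracket2} integrate to $O(1)$, again by stationarity. The error from \eqref{e:bracket} is at most
\[
C\beta\int_0^\infty\big(e^{-x/2}+2\PP(|Y|>x/4)\big)\,dx\le C\beta\,(1+\EE|Y|).\qedhere
\]
\end{proof}

\subsection{The profile at a fixed time}

For $\mu\in(0,1]$, define the rescaled profile
\[
B_s^\mu(x)=\mu\big(h^p(s,x/\mu^2)-h^p(s,0)-px/\mu^2\big).
\]

\begin{prop}\label{p:profile}
Theorem~\ref{thm:main}(iv) holds, and $\PP(|u(z)-p|>r)\le Ce^{-cr^2}$ for every $z$. Moreover, there is a function $\eta(\beta,\mu)\le C$, tending to zero as $(\beta,\mu)\to0$, with the following property. For all $s$ and $p$, the laws of $B_s^\mu$ and $B_0^\mu$ have a coupling such that
\begin{equation}\label{e:coupling}
\EE\sup_x\big(|B_s^\mu(x)-B_0^\mu(x)|-|x|\big)\le\eta(\beta,\mu).
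\end{equation}
\end{prop}

\begin{proof}
We drop the time $s$ from the notation. Take finitely many points $x_j$, and coefficients $n_j$ with sum zero. Put
\[
Y=\sum_jn_j\big(h(x_j)-px_j\big)=\int g\,(u-p),\qquad g(x)=-\tfrac12\sum_jn_j\sgn(x-x_j).
\]
Apply \eqref{e:ward} to $h(x)-h(x-L)$ and $\varphi(Y)$, where $\varphi$ is a polynomial or a complex exponential, and let $L\to\infty$. By mixing, $\EE[u(x-L)\varphi(Y)]\to p\,\EE\varphi(Y)$. By \eqref{e:bracket}, $\sum_jn_jA(x-L,x_j)\to0$. Integrating against $g$, we obtain
\begin{equation}\label{e:stein}
\EE[Y\varphi(Y)]=\EE[\mathcal T\varphi'(Y)],\qquad \mathcal T=-\sum_jn_j\int g(x)A(x,x_j)\,dx .
\end{equation}
Lemma~\ref{l:bracket} gives the deterministic bound
\begin{equation}\label{e:kernel}
\Big|\mathcal T-\tfrac12\int g^2\Big|\le C\big(\beta\|g\|_{L^1}+\|g\|_{L^\infty}\big)\sum_j|n_j| .
\end{equation}

First let $Y$ be a single increment over a distance $r$. Taking $\varphi(Y)=Y$ proves (iv). In this case \eqref{e:bracket} also gives $|\mathcal T|\le C\min(r,r^2)$. By induction on $n$ in \eqref{e:stein},
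\[
\EE Y^{2n}\le\big(Cn\min(r,r^2)\big)^n .
\]
Dividing by $r^{2n}$ and letting $r\to0$ gives the tail bound for $u$.

By Kolmogorov's criterion, the processes $B_s^\mu$ are tight, and $\EE\sup_{|x|\le R}|B_s^\mu(x)|^4\le CR^2$. Summing over dyadic $R$ gives
\[
\EE\sup_{|x|\ge R}\big(|B_s^\mu(x)|-|x|/2\big)_+\le C/R .
\]
In particular the left side of \eqref{e:coupling} is bounded for any coupling.

For a fixed linear combination of values of $B_s^\mu$, the right side of \eqref{e:kernel} is $O(\beta+\mu^2)$. We use \eqref{e:stein} with exponentials. It shows that along any sequence with $(\beta,\mu)\to0$, and with arbitrary $s$ and $p$, both $B_s^\mu$ and $B_0^\mu$ converge in law to two-sided Brownian motion with variance $\frac12$. Skorokhod's representation and the two preceding bounds now give \eqref{e:coupling}.
\end{proof}

\begin{cor}\label{c:weights}
Let $t\ge2$ and $L_t=(1+|p|+\log t)^M$. Then
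\[
\EE\iint\frac{G}{\varpi(u)}\le CtL_t,\qquad \EE\,|X-\E X|^2\le C\beta^{-1}L_t\,m_t''(p)+C .
\]
\end{cor}

\begin{proof}
By \eqref{e:gauss} and $\E e^{|X_s|}\le2e^{2t}$, the kernel $G$ has a deterministic majorant on $[0,t]\times\RR$ with integral $O(t^2)$. The tail bound for $u$ therefore gives
\[
\EE\iint G\,(1+|u-p|)^M\mathbf 1_{|u-p|>\log t}\le Ct^{-2}.
\]
Where $|u-p|\le\log t$, we have $1/\varpi(u)\le L_t$. This proves the first claim.

For the second, \eqref{e:energy} gives $\E|X-\E X|^2=2\iint Gw^2$. Here $w=\d_xg$, with $\lL g=0$ and $g(0,y)=y$. Since $|g(s,y)-y|\le s$, the bounds \eqref{e:gauss} imply $w\le Ct$. We split the integral in the same way and use Corollary~\ref{c:convex}(a).
\end{proof}

\section{Curvature and the spread of characteristics}\label{s:curv}

\subsection{A lower bound on the curvature}

\begin{prop}\label{p:shear}
For $t\ge2$ and all $p$, we have $m_t''(p)\ge c\beta t/L_t$.
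\end{prop}

\begin{proof}
For $\alpha\in\RR$, let $h^{p,\alpha}$ have the same initial data as $h^p$ and solve
\[
\d_th=\d_x^2h+\beta F(\d_xh)+\alpha\,\d_xh+\xi^\alpha,\qquad
\xi^\alpha(t,x)=\int\theta\big(t-s,\,x-y+\alpha(t-s_+)\big)\,W(ds\,dy).
\]
The sheared field $W(s,y+\alpha s_+)$ is again a white noise. Hence $h^{p,\alpha}(t,0)$ has the law of $h^p(t,\alpha t)$, and its mean is $m_t(p)+\alpha pt$.

Differentiate this identity twice at $\alpha=0$, in the direction $(1,\nu)$ of the $(p,\alpha)$-plane. This gives
\begin{equation}\label{e:shear}
m_t''(p)+2\nu t=\EE\iint G\,\big(\beta F''(u)w^2+2\nu w+\nu^2\d_\alpha^2\xi\big),
\end{equation}
where now $w=\d_xg$, with $\lL g=\nu(u+\d_\alpha\xi)$ and $g(0,y)=y$. This $w$ has no sign, so we need the full strength of Lemma~\ref{l:1d}. Conditioning as in Proposition~\ref{p:convex}, with $N=G(z)$, we get
\begin{equation}\label{e:signed}
\EE\iint GF''(u)w^2\ge c\,\EE\iint G\varpi(u)w^2-C\,\EE\sum_Q\iint\mathbf 1_Q\,G\,\dot w^2 .
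\end{equation}

Fix a square $Q$ that meets the strip $[0,t]\times\RR$. Let $(s_Q,y_Q)$ be a latest point of their intersection, and put $I_Q=[(s_Q-T)_+,s_Q]$. The function $\dot g$ vanishes at the start of $I_Q$. By Lemma~\ref{l:response}, on $I_Q\times\RR$ we have
\[
|\lL\dot g|=\big|\beta F''(u)\dot u\,w+\nu(\dot u+\d_\alpha\dot\xi)\big|\le C\big(\beta\varpi(u)|w|+|\nu|\big)e^{-|y-y_Q|}.
\]
Duhamel's formula and Jensen's inequality give $\langle G,\dot g^2\rangle_s\le T\int_{I_Q}\int G(\lL\dot g)^2$ for $s\in I_Q$. Applying \eqref{e:green} to $\dot g^2$, we deduce that
\[
\int_{I_Q}\!\int G\,\dot w^2\le\int_{I_Q}\!\int G\,|\dot g|\,|\lL\dot g|\le T\int_{I_Q}\!\int G\,(\lL\dot g)^2 .
\]
The sum over $Q$ in \eqref{e:signed} is therefore at most $C\beta^2\iint G\varpi(u)w^2+C\nu^2t$. For small $\beta$, its first part is absorbed by the positive term.

We return to \eqref{e:shear} and use $c\beta\varpi w^2+2\nu w\ge-\nu^2/(c\beta\varpi)$, followed by Corollary~\ref{c:weights}. The proof of that corollary also gives $\EE\iint G|\d_\alpha^2\xi|\le Ct\log t$. Altogether,
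\[
m_t''(p)+2\nu t\ge-C_1\nu^2tL_t/\beta .
\]
Now choose $\nu=-\beta/(C_1L_t)$.
\end{proof}

\subsection{Curvature controls the spread}

The next bound replaces the main inequality of the coupling method. As in \cite{CG,BS}, we compare nearby slopes and close the estimate with the variance identity.

\begin{prop}\label{p:spread}
For large $t$, all $|p|\le t^{1/(8M)}$ and all $0<\delta\le t^{-1/4}$,
\[
\ell_t(p)\le C\big(\Delta_t(p,\delta)+\delta^{-2}\big).
\]
\end{prop}

\begin{proof}
Abbreviate $\ell=\ell_t(p)$, $\Delta=\Delta_t(p,\delta)$ and $x_*=m_t'(p)$. For $r\in[-1,1]$ and $q=p+\delta r$, put
\[
H(r)=h^q(t,0)-h^q(0,x_*)-m_t(p)+px_* .
\]
Then $H'(r)=\delta(\E X^q-x_*)$, and $|\EE H(r)|\le\delta\Delta$ by convexity of $m_t$. Proposition~\ref{p:var} and \eqref{e:order} give
\[
n:=\EE\int_{-1}^1H^2\le C\big(1+\ell+\Delta+\delta^2\Delta^2\big).
\]

Fix $\chi\in C_c^\infty(-1,1)$, with values in $[0,1]$ and equal to $1$ on $[-\frac12,\frac12]$. Set
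\[
\mathcal A=\int\chi^4(H')^2,\qquad Z=\sup\chi|H|,\qquad \Phi=Z+\beta^{-1}.
\]
Since $|\dot h|\le C$, the variable $\Phi$ is slowly varying. From $Z^2\le\int|(\chi^2H^2)'|$ we get
\[
\EE Z^2\le2(n\,\EE\mathcal A)^{1/2}+Cn .
\]
Integration by parts gives
\[
\mathcal A=-\int\chi^4HH''+\tfrac12\int(\chi^4)''H^2\le\Phi\int\chi^3|H''|+C\int H^2 .
\]
Corollary~\ref{c:convex}(a) allows us to remove the absolute value under the expectation. Integrating by parts twice more,
\[
\EE\mathcal A\le C\,\EE\Big[\Phi\int(\chi^3)''H\Big]+Cn\le C\sqrt n\,\big((n\,\EE\mathcal A)^{1/4}+\sqrt n+\beta^{-1}\big).
\]
As $\mathcal A$ is bounded, it follows that $\EE\mathcal A\le C(n+\beta^{-2})$.

This controls $\E X^q-x_*$. For $X^q-\E X^q$ we use Corollary~\ref{c:weights}, noting that $\beta^{-1}L_t\le t^{1/4}\le\delta^{-1}$ for large $t$. Together these give
\[
\int_{-1/2}^{1/2}\EE|X^{p+\delta r}-x_*|^2\,dr\le C\delta^{-2}\big(n+\Delta+\delta^{-2}\big).
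\]
By Corollary~\ref{c:convex}(b), the integrand is at least $\EE(X^p-x_*)_+^2$ for $r>0$, and at least $\EE(X^p-x_*)_-^2$ for $r<0$. Hence
\[
\ell^2\le C\delta^{-2}\ell+C(\Delta+\delta^{-2})^2,
\]
which implies the claim.
\end{proof}

\subsection{The spread controls the curvature}

From now on $\|\cdot\|_r$ denotes the $L^r$ norm under $\EE$.

\begin{prop}\label{p:curv}
For all $t$ and $p$,
\[
m_t''(p)\le C\big(1+\|X^p-m_t'(p)\|_{7/4}\big)^{3/2}\le C\big(1+\ell_t(p)\big)^{3/2}.
\]
\end{prop}

\begin{proof}
Let a hat denote the Fourier transform in space, and put $\Theta(\zeta)=\int e^{\zeta^2s}\hat\theta(s,\zeta)\,ds$. Choose $\zeta_0$ so that $|\Theta|\ge\frac12$ on $[-\zeta_0,\zeta_0]$. Suppose that $g'\in L^2$ has its spectrum in this interval, and define $e_g$ by
\[
\hat e_g(s,\zeta)=-2i\zeta\,e^{\zeta^2(s+2)}\,\Theta(\zeta)^{-1}\,\widehat{g'}(\zeta)\,\mathbf 1_{s\le-1}.
\]
Then $\|e_g\|_{L^2}\le C\|g'\|_{L^2}$. Shifting $W$ by $e_g$ adds $g'$ to $\Psi(0,\cdot)$, and leaves $\xi$ unchanged at positive times. By \eqref{e:variation} and the Cameron--Martin formula,
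\begin{equation}\label{e:cm}
\EE\nabla^2h[f_1,g]=\EE\big[f_1(X)\,W(e_g)\big].
\end{equation}

Let $x_*=m_t'(p)$ and $R_j=2^j(1+\|X-x_*\|_{7/4})$. Fix an even Schwartz probability density with spectrum in $[-\zeta_0,\zeta_0]$, and let $V$ be an independent variable with this density. For $j\ge0$, let $g_j(y)$ be the mean over $V$ of $y-x_*+V$ truncated to $[-R_j,R_j]$. Put $g_{-1}=0$.

Then $\|g_j'\|_{L^2}^2\le2R_j$, and $g_j(y)\to y-x_*$. By \eqref{e:energy} and the symmetry of $\nabla^2h$,
\[
m_t''(p)=\lim_{j\to\infty}\EE\nabla^2h[g_j,g_j]=\sum_{j\ge0}\EE\nabla^2h[g_j-g_{j-1},\,g_j+g_{j-1}].
\]
By \eqref{e:cm} and H\"older's inequality, the $j$-th term is at most $CR_j^{1/2}\|(g_j-g_{j-1})(X)\|_{8/7}$. For $j=0$ this is at most $CR_0^{3/2}$. For $j\ge1$ it is at most
\[
CR_j^{3/2}\,\PP\big(|X-x_*+V|>R_{j-1}\big)^{7/8}\le CR_0^{3/2}\,2^{3j/2-49j/32}.
\]
The sum over $j$ converges.
\end{proof}

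\section{Large times}\label{s:large}

\subsection{Almost additivity of the mean height}

Put $\eE_t(p)=\sup_{s\ge0}|m_{s+t}(p)-m_s(p)-m_t(p)|$.

\begin{lem}\label{l:add}
For $t\ge2$, $|p|\le t^{1/8}$ and $\mu\in(0,1]$,
\[
\eE_t(p)\le\frac{\eta(\beta,\mu)}{\mu}+\mu\big(\ell_t(p)+\Delta_t(p,\mu)\big)+Ct^{1/5}.
\]
\end{lem}

\begin{proof}
For a deterministic function $g$, let $\mathcal S(g)$ be the expected value at $(t,0)$ of the solution started from $g$ at time $1$. The functional $\mathcal S$ is monotone and commutes with adding constants. We first deal with the time correlation of the noise by showing that
\begin{equation}\label{e:restart}
m_{s+t}(p)=\EE\,\mathcal S\big(h^p(s,\cdot)\big)+O(t^{1/5}).
\end{equation}

The profile $h^p(s,\cdot)$ is independent of $\xi$ after time $s+1$. So the expectation on the right is the mean at $(s+t,0)$ of the solution restarted from this profile at time $s+1$. Let
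\[
V_j=\sup_{y\in[j,j+1]}|h^p(s+1,y)-h^p(s,y)| .
\]
Duhamel's formula and the tail bound for $u$ give $\|V_j\|_{40}\le C(1+|p|)$. Hence $\sup_jV_j(1+|j|)^{-1/20}$ has mean at most $C(1+|p|)$. The restarted solution differs from $h^p$ by an average of their initial difference along a diffusion with bounded drift. The mean error is thus at most $C(1+|p|)t^{1/20}$, which proves \eqref{e:restart}.

Let $x_*=m_t'(p)$ and $f_\nu(y)=py+\nu|y-x_*|$ for $|\nu|\le\mu$. The difference $h^{f_\nu}-h^p$ changes by $O(1)$ between times $0$ and $1$. So the same argument gives
\[
\EE h^{f_\nu}(t,0)=\EE\,\mathcal S\big(h^{f_\nu}(0,\cdot)\big)+O(t^{1/5}).
\]

Now set $g_s=h^p(s,\cdot)-h^p(s,x_*)$. By \eqref{e:coupling}, we can couple the laws of $g_s$ and $g_0$ so that
\[
|g_s(y)-g_0(y)|\le\mu|y-x_*|+Z,\qquad \EE Z\le\eta(\beta,\mu)/\mu .
\]
Using the monotonicity of $\mathcal S$ and $\EE h^p(s,x_*)=m_s(p)+px_*$, we find that
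\[
\EE h^{f_{-\mu}}(t,0)-\EE Z-Ct^{1/5}\le m_{s+t}(p)-m_s(p)\le\EE h^{f_\mu}(t,0)+\EE Z+Ct^{1/5}.
\]
Finally, $\d_\nu\EE h^{f_\nu}(t,0)=\EE|X^{f_\nu}-x_*|$, which is bounded by \eqref{e:order}.
\end{proof}

Taking $\mu=t^{-1/2}$ and using the trivial bound $\ell_t+\Delta_t\le Ct$ gives $\eE_t\le C\sqrt t$. So the limit $v$ exists and is convex, and
\begin{equation}\label{e:velocity}
|m_t(p)-tv(p)|\le\eE_t(p).
\end{equation}

We will use the following comparison of difference quotients several times. Suppose that $m$ and $\tilde m$ are convex, and that $|m-\tilde m|\le\eE$ on $[p-2\delta,p+2\delta]$. Then
\begin{equation}\label{e:quot}
\tilde m'(p-2\delta)-2\eE/\delta\le m'(p-\delta)\le m'(p+\delta)\le\tilde m'(p+2\delta)+2\eE/\delta ,
\end{equation}
where either one-sided derivative may be used.

\subsection{Every slope}

\begin{prop}\label{p:every}
Let $\kappa>0$. If $\beta$ is small enough in terms of $\kappa$, there is $C_{\beta,\kappa}$ such that
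\[
m_t''(p)\le C_{\beta,\kappa}\,(1+|p|)^{16M}\,t^{1+\kappa}\qquad\text{for all $t\ge1$ and all }p .
\]
\end{prop}

\begin{proof}
Define
\[
\lambda_t=1+\sup_p\,(1+|p|)^{-16M}\,m_t''(p)/t ,
\]
which is at most $Ct$ by \eqref{e:trivial}. We claim that there is $C_*$, depending only on $F$ and $\theta$, with the following property. For each integer $K\ge2$, if $\beta$ is small in terms of $K$ and $t$ is large in terms of $\beta$ and $K$, then
\begin{equation}\label{e:step}
\lambda_{Kt}\le C_*\lambda_t .
\end{equation}
The proposition follows by choosing $K$ with $K^\kappa\ge C_*$ and iterating.

Slopes with $1+|p|\ge t^{1/(8M)}$ contribute at most $CK/t$ to $\lambda_{Kt}$, by \eqref{e:trivial}. Fix any other $p$, and put
\[
\Lambda=(1+|p|)^{16M}\lambda_t\,t\ge t .
\]
Then $m_t''\le C\Lambda$ on $[p-1,p+1]$. Proposition~\ref{p:spread} with $\delta=\Lambda^{-1/3}$ gives $\ell_t(q)\le C\Lambda^{2/3}$ for $|q-p|\le\frac12$.

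Next, apply Lemma~\ref{l:add} with $\mu=\Lambda^{-1/3}/K$. For small $\beta$ and large $t$, we have $\eta(\beta,\mu)\le K^{-2}$ and $t^{1/5}\le\Lambda^{1/3}/K$. Therefore $\eE_t(q)\le C\Lambda^{1/3}/K$, and so
\[
|m_{Kt}(q)-Km_t(q)|\le C\Lambda^{1/3}\qquad\text{for }|q-p|\le\tfrac12 .
\]
Now use \eqref{e:quot} on the finer scale $\delta=(K\Lambda)^{-1/3}$. It gives
\[
\Delta_{Kt}(p,\delta)\le CK\Lambda\delta+C\Lambda^{1/3}/\delta\le C(K\Lambda)^{2/3}.
\]
Proposition~\ref{p:spread} at time $Kt$ yields $\ell_{Kt}(p)\le C(K\Lambda)^{2/3}$. Proposition~\ref{p:curv} turns this into $m_{Kt}''(p)\le CK\Lambda$. No constant depends on $K$ or $\beta$, so \eqref{e:step} holds.
\end{proof}

\subsection{Almost every slope}

From here on, constants may also depend on $\beta$, $\kappa$ and $p$.

Apply Proposition~\ref{p:every} with exponent $\kappa/8$. We then use Proposition~\ref{p:spread} and Lemma~\ref{l:add} with $\delta=\mu=t^{-1/3-\kappa/24}$. Locally uniformly in $p$, they give
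\begin{equation}\label{e:every}
\ell_t(p)\le Ct^{2/3+\kappa/12},\qquad \eE_t(p)\le Ct^{1/3+\kappa/24}.
\end{equation}
By \eqref{e:velocity} and \eqref{e:quot}, both one-sided derivatives of $v$ satisfy
\begin{equation}\label{e:drift}
|tv'(p)-m_t'(p)|\le Ct^{2/3+\kappa/12}.
\end{equation}
The right side is $o(t)$, so these derivatives agree. Thus $v\in C^1$.

\begin{prop}\label{p:ae}
If $v$ is twice differentiable at $p$, then for large $t$,
\[
\ell_t(p)+|tv'(p)-m_t'(p)|\le Ct^{2/3}.
\]
\end{prop}

\begin{proof}
Since $v'$ is bounded, we have $|v'(q)-v'(p)|\le C|q-p|$ for all $q$. Let
\[
\Sigma=\sup_{\delta\ge t^{-1/3}}\frac{\Delta_t(p,\delta)}{\delta t}.
\]
By \eqref{e:trivial} this is finite, and the range $\delta\ge1$ contributes at most $2$.

Let $t^{-1/3}\le\delta\le1$, and put $\mu=\iota\,t^{-1/3}$ with $\iota\in(0,1)$ to be chosen. Lemma~\ref{l:add} and Proposition~\ref{p:spread} give, for $|q-p|\le2\delta$,
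\[
\eE_t(q)\le C/\mu+C\mu\,\Delta_t(p,3\delta)\le C\big(\iota^{-1}+\iota\Sigma\big)\,\delta^2t .
\]
By \eqref{e:velocity} and \eqref{e:quot}, it follows that
\[
|m_t'(p\pm\delta)-tv'(p)|\le C\big(\iota^{-1}+\iota\Sigma\big)\,\delta t ,
\]
where $C$ does not depend on $\iota$. Choosing $\iota$ small gives $\Sigma\le C$. Now take $\delta=t^{-1/3}$ in the last display and in Proposition~\ref{p:spread}.
\end{proof}

\subsection{The exponents -- proof of Theorem~\ref{thm:main}(i)--(iii)}\label{s:end}

We have shown that $v$ exists, is convex and is $C^1$. By Proposition~\ref{p:shear} and \eqref{e:velocity}, for fixed $\delta\in(0,1]$,
\[
v(p+\delta)+v(p-\delta)-2v(p)\ge c\,\delta^2(\log t)^{-M}-Ct^{-1/2}.
\]
This is positive for large $t$, which proves (i). Being convex, $v$ is twice differentiable almost everywhere.

By Proposition~\ref{p:var}, it remains to estimate $\EE|X-x_*|$. For the upper bounds, take $x_*=v'(p)t$ and note that
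\[
\EE|X-v'(p)t|\le\ell_t(p)+|tv'(p)-m_t'(p)| .
\]
This is bounded by Proposition~\ref{p:ae} in case (ii), and by \eqref{e:every} and \eqref{e:drift} in case (iii).

For the lower bounds, put $Y=X-m_t'(p)$. Since $\EE Y=0$, we have $\EE|X-x_*|\ge\frac12\|Y\|_1$ for every $x_*$. Propositions~\ref{p:shear} and~\ref{p:curv} give $\|Y\|_{7/4}\ge ct^{2/3}(\log t)^{-2M/3}$ for large $t$. By H\"older's inequality,
\[
\|Y\|_1\ge\frac{\|Y\|_{7/4}^7}{\|Y\|_2^6}\ge c\,t^{14/3}(\log t)^{-14M/3}\,\ell_t(p)^{-6}.
\]
In case (ii), this is at least $ct^{2/3}(\log t)^{-14M/3}$. In case (iii), it is at least $ct^{2/3-\kappa/2}(\log t)^{-14M/3}$. For large $t$ these imply the stated bounds. \qed

\end{document}
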